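\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\renewcommand{\k}{\Bbbk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Local systems on arrangement complements in the presence of resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cohomology of local systems on the complement of an arbitrary complex hyperplane arrangement, with no nonresonance hypothesis on the intersections of the hyperplanes. We prove that a rank one local system with cohomology in degree $p$ is trivial along some flat of codimension at most $2p$. This bound is sharp, and it extends to local systems of any finite rank. We also prove that, if no meridian has eigenvalue $1$ and the rank of the arrangement is at least $(2p+2)^8$, then the cohomology in degree $p$ is carried by a hypersurface in a generic linear section. It follows that the holomorphic $p$-forms on all abelian covers branched along arrangements come from subarrangements of rank bounded in terms of $p$ alone. We give further applications to Milnor fibers and character sums.
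\end{abstract}

\maketitle

\section{Introduction}

\subsection{Vanishing theorems and resonance}
Let $\A$ be a finite set of linear hyperplanes in a complex vector space $V$, with complement $M=M(\A)$. A \emph{flat} is an intersection of members of $\A$, possibly $V$ itself. A basic problem is to decide which local systems on $M$ have cohomology in a given degree $p$. In rank one, over an algebraically closed field $\k$, a local system $\L_t$ is determined by its monodromies $t_H\in\k^*$ around the hyperplanes. The problem is then to locate the \emph{characteristic variety}
\[
\V^p(\A)=\{t\in(\k^*)^{\A} \mid H^p(M,\L_t)\neq 0\}.
\]

The theorems of Kohno \cite{Ko}, Esnault--Schechtman--Viehweg \cite{ESV}, Schechtman--Terao--Varchenko \cite{STV}, and Cohen--Dimca--Orlik \cite{CDO} give vanishing when the monodromy \emph{around} certain flats does not have $1$ as an eigenvalue. Denham, Suciu and Yuzvinsky \cite{DSY}, and then Denham and Suciu \cite{DS}, carried this principle over to general coefficient modules and to arrangements of hypersurfaces. Recently, Xie \cite{Xie} showed that resonant flats may be allowed, provided no nonzero nonnegative combination of them covers all the hyperplanes evenly.

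For the local systems of greatest interest, such as those which compute the cohomology of the Milnor fiber, resonant flats may be present in every hyperplane, and in any number. In degree one there is a structure theory for this situation. The components of $\V^1(\A)$ through the identity come from multinets \cite{FY}, and by Pereira and Yuzvinsky \cite{PY} a multinet has rank at most $5$. Our aim is to prove structure theorems of this kind in every degree, for every arrangement, and for individual local systems.

\subsection{Monodromy along flats}
The first result concerns the monodromy \emph{along} a flat $X$. Put
\[
\A_X=\{H\in\A\mid H\supseteq X\},\qquad \A^X=\{H\cap X\mid H\in\A\setminus\A_X\}.
\]
Pushing $M(\A^X)$ slightly off $X$ and into $M$, we obtain from each local system $\L$ on $M$ a local system $\L^X$ on $M(\A^X)$; see \S\ref{subsec:tubes}. If $\L=\L_t$, the monodromy of $\L^X$ around $K\in\A^X$ is $\prod_{H\cap X=K}t_H$.

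\begin{theorem}\label{thm:flat}
Let $\L$ be a local system of rank $N$ over $\k$ on $M(\A)$. If $H^p(M,\L)\ne0$, then there is a flat $X$ with
\[
\codim X\le 2p+N-1
\]
such that $\L^X$ has a trivial composition factor. In particular,
\[
\V^p(\A)\subseteq\bigcup_{\codim X\le 2p}T_X,\qquad\text{where}\quad
T_X=\Big\{t \ \Big|\ \prod_{H\cap X=K}t_H=1\ \text{ for all } K\in\A^X\Big\}.
\]
\end{theorem}

The subtori $T_X$ depend only on the intersection lattice. The theorem applies to all points of $\V^p(\A)$, including isolated points and points on translated components, in any characteristic. The number $2p$ cannot be lowered (Remark~\ref{rem:sharp}).

A nonresonance condition removes subtori of codimension one. By contrast, $T_X$ has codimension $|\A^X|$, which is often almost the dimension of the whole character torus. For the braid arrangement on $n\ge 2p$ strands, for instance, the torus has dimension $\binom n2$, while the theorem gives $\dim\V^p\le\binom n2-\binom{n-2p}2\le 2pn$.

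\subsection{Arrangements of large rank}
Write $U=\PP(M)$, and let $\gamma_H\in\pi_1(U)$ be a meridian of $H$. The naive analogue in degree $p$ of the Pereira--Yuzvinsky bound is false: there are arrangements of arbitrarily large rank and characters with $t_H\neq1$ for all $H$ and $H^2(U,\L_t)\ne0$ (Remark~\ref{rem:spike}). In those examples the cohomology comes from a divisor in $U$. Our second result shows that this is the only way in which the analogue can fail.

\begin{theorem}\label{thm:rank}
Let $k\ge2$, let $\A$ be an essential arrangement of rank $r\ge(2k)^8$, and let $\Lambda\subset\PP(V)$ be a $k$-plane transverse to all flats. There is a hypersurface $Z\subset\Lambda$ with the following property. If $\L$ is any local system of abelian groups on $U$ on which $\gamma_H-1$ is invertible for every $H\in\A$, then the restriction map
\[
H^p(U,\L)\longrightarrow H^p\big((U\cap\Lambda)\setminus Z,\L\big)
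\]
is zero for all $p<k$.
\end{theorem}

By the Lefschetz theorem, $H^p(U,\L)\cong H^p(U\cap\Lambda,\L)$ for $p<k$. Thus all of this cohomology is supported on one hypersurface, which does not depend on $\L$. Nothing is assumed about flats of codimension $2$ or more, nor about the number of hyperplanes.

A nonzero holomorphic form never becomes exact on a Zariski open set. For such forms, therefore, we get a rank bound without exceptions.

\begin{theorem}\label{thm:forms}
Let $\A$ be any arrangement, let $Y$ be a smooth projective model of a connected finite abelian cover of $U$, and let $p\ge1$. Then every holomorphic $p$-form on $Y$ is a sum of forms, each pulled back from a cyclic cover of $\PP(V/X)$ branched along $\A_X$, for some flat $X$ with $\codim X<(2p+2)^8$.
\end{theorem}

\subsection{Milnor fibers and character sums}
In \S\ref{sect:apps} we deduce a new divisibility condition on the monodromy of the Milnor fiber in each degree. We also show that a sum $\sum_x\prod_H\chi_H(\ell_H(x))$ over a finite field can be large only if the summand becomes trivial along a flat of small codimension, with a sharp exponent.

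These results have limits. The bound $(2p+2)^8$ is surely far from optimal; our examples only reach rank $4p$. Moreover, the theorems do not decide whether $\V^1$ of a line arrangement is combinatorially determined.

\subsection{Methods and earlier work}
The proof of Theorem~\ref{thm:flat} starts as in Libgober \cite{Li} and \cite{CDO}, by restricting a perverse sheaf to one hyperplane. We then stratify that hyperplane using cohomology with supports, which leads back to the same problem on a flat. Exact sequences involving restrictions to flats also appear in \cite{Xie}. The conclusion is reminiscent of the ``nucleus'' of a depth-three polynomial identity, introduced by Saxena and Seshadhri \cite{SS}, who also prove rank bounds for such identities.

Theorem~\ref{thm:rank} rests on showing that the strict transforms of the hyperplanes support a big divisor on a blowup of $\Lambda$. On surfaces, positivity has been used in this way by Nori \cite{No} and, for line arrangements, by Xie, Yu and Zheng \cite{XYZ}. We obtain positivity from a balanced Hermitian metric, as constructed by Barthe \cite{Ba} and Forster \cite{Fo}. Related scaling arguments underlie the Sylvester--Gallai theorems of \cite{DSW} and the inequalities of de Borbon and Panov \cite{BP}. The new ingredient is a count which controls the flats of all codimensions and all multiplicities at once.

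\section{Restricting local systems to flats}\label{sect:flat}

\subsection{Tubes}\label{subsec:tubes}
Fix a Hermitian metric on $V$. For a flat $X$, put $X^\circ=M(\A^X)$ and $W=X^\perp$, and let $M_X\subseteq W$ be the complement of the hyperplanes of $\A_X$. For $x\in X^\circ$, let $\epsilon(x)$ be the distance from $x$ to the union of the hyperplanes not containing $X$, or $1$ if there are none. The map
\[
X^\circ\times W\to V,\qquad (x,y)\mapsto x+\epsilon(x)\,y/(1+|y|)
\]
is a homeomorphism onto an open neighborhood $\Omega_X$ of $X^\circ$. It identifies $\Omega_X\cap H$ with $X^\circ\times(H\cap W)$ for $H\in\A_X$, and $\Omega_X\cap M$ with $X^\circ\times M_X$.

\begin{definition}
For a local system $\L$ on $M$, let $\L^X$ be its restriction to $X^\circ\times\{v\}$, where $v\in M_X$.
\end{definition}

Since $M_X$ is connected, the isomorphism class of $\L^X$ does not depend on $v$. For flats $X'\subseteq X$ we have
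\begin{equation}\label{eq:trans}
(\L^X)^{X'}\cong\L^{X'}.
\end{equation}
Indeed, the left side is the pullback of $\L$ along a map $x\mapsto x+a(x)v'+b(x)v$, where $v'\in X\cap X'^\perp$ and $v\in X^\perp$ are generic. By a homotopy we may take $a$ small and $0<b\le\eta a$, for a small constant $\eta$. The admissible pairs $(a,b)$ form a convex set, so we may even take $b=\eta a$. This gives the map defining $\L^{X'}$.

An irreducible finite-dimensional representation of a product of two groups over $\k$ is an external tensor product. Hence the composition factors of $\L|_{\Omega_X\cap M}$ have the form $P\boxtimes Q$, where $P$ and $Q$ are irreducible local systems on $X^\circ$ and $M_X$. Each such $P$ is a composition factor of $\L^X$.

\subsection{A recursion}
We use two standard facts.
\begin{enumerate}
\item[(F1)] If a complex $\F$ on a vector space is constant along the orbits of $\mathbb{R}_{>0}$, then $R\Gamma(\F)=i_0^*\F$ and $R\Gamma_c(\F)=i_0^!\F$, where $i_0$ is the inclusion of the origin \cite[Prop.~3.7.5]{KS}.
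\item[(F2)] If $j$ is the inclusion of an arrangement complement in $\C^d$ and $Q$ is a local system of finite rank, then $Rj_*Q[d]$ is perverse. A perverse sheaf on an affine variety has no compactly supported cohomology in negative degrees \cite[\S4.1]{BBD}.
\end{enumerate}

\begin{proposition}\label{prop:rec}
Let $\L$ be a local system of finite rank with $H^p(M,\L)\ne0$, and let $H_0\in\A$. Then there are a flat $X\subseteq H_0$, of codimension $d$ in $V$, and a composition factor $P\boxtimes Q$ of $\L|_{\Omega_X\cap M}$, such that
\[
H^q(X^\circ,P)\ne0\quad\text{for some } q\le p-d+1.
\]
If $d=1$, then $Q$ is trivial.
\end{proposition}

\begin{proof}
Let $j\colon M\to V$ be the inclusion and put $\F=(Rj_*\L)|_{H_0}$. By (F1), both $H^p(M,\L)$ and $H^p(H_0,\F)$ are the degree $p$ stalk cohomology of $Rj_*\L$ at the origin. So $H^p(H_0,\F)\neq0$.

Filter $H_0$ by the closed sets formed by the flats in $H_0$ of dimension at most $a$, for $a=0,1,\dots$. The exact sequences of cohomology with supports yield a flat $X\subseteq H_0$ such that
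\[
H^p_{X^\circ}(\Omega_X\cap H_0,\F)\ne0 .
\]
This group depends only on $\L|_{\Omega_X\cap M}$, and short exact sequences of local systems give long exact sequences of such groups. It therefore remains nonzero when $\L|_{\Omega_X\cap M}$ is replaced by a suitable composition factor $P\boxtimes Q$.

Let $\mathcal K$ be the derived direct image of $Q$ under $M_X\hookrightarrow W$, and put $C=i_0^!(\mathcal K|_{H_0\cap W})$. By the product structure of $\Omega_X$ and the K\"unneth formula,
\begin{equation}\label{eq:kun}
\bigoplus_{q+s=p}H^q(X^\circ,P)\otimes H^s(C)\neq0 .
\end{equation}
Since $\mathcal K$ is a direct image from the complement of a closed set containing $0$, we have $R\Gamma_c(W,\mathcal K)=i_0^!\mathcal K=0$. Using (F1) again, we get
\[
C=R\Gamma_c(H_0\cap W,\mathcal K)=R\Gamma_c(W\setminus H_0,\mathcal K)[1].
\]
The variety $W\setminus H_0$ is affine and $\mathcal K[d]$ is perverse, so $H^s(C)=0$ for $s<d-1$. With \eqref{eq:kun}, this proves the first claim.

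If $d=1$, then $C=R\Gamma_c(\C^*,Q)[1]$ with $Q$ of rank one. This complex is zero unless $Q$ is trivial.
\end{proof}

\subsection{The codimension bound}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
We use induction on $\dim V$. Some composition factor of $\L$ has nonzero $H^p$, so we may assume that $\L$ is irreducible. If $\L$ is trivial, take $X=V$.

Otherwise, since $\pi_1(M)$ is generated by meridians, the meridians of some $H_0\in\A$ act nontrivially on $\L$. Apply Proposition~\ref{prop:rec} to this $H_0$, obtaining $X$, $d$, $q$ and $P\boxtimes Q$. Let $N'\le N$ be the rank of $P$.

If $d=1$, then $N'<N$. For otherwise $\L|_{\Omega_X\cap M}=P\boxtimes Q$ with $Q$ trivial, and the meridian of $H_0$ would act trivially.

By induction, there is a flat $X'$ of $\A^X$, of codimension at most $2q+N'-1$ in $X$, such that $P^{X'}$ has a trivial composition factor. By \eqref{eq:trans}, so does $\L^{X'}$. Finally,
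\[
\codim_V X'\le d+2(p-d+1)+N'-1=2p+(2-d)+N'-1.
\]
This is at most $2p+N-1$, both when $d\ge2$ and when $d=1$.

For $\L=\L_t$, the local system $\L^X$ is trivial exactly when $t\in T_X$.
\end{proof}

\begin{remark}\label{rem:sharp}
Take three lines in $\C^2$, each with monodromy $e^{2\pi i/3}$. Then $H^1\neq0$, and the only flat along which the local system is trivial is the origin. For the product of $p$ copies, $H^p\ne0$ by the K\"unneth formula, and the only such flat is again the origin, which has codimension $2p$.
\end{remark}

\section{Arrangements of large rank}\label{sect:rank}

In this section $\A$ is essential of rank $r$, with defining forms $\ell_H\in V^*$, and $k\ge2$ is fixed. We identify a flat with the set of hyperplanes containing it, and write $\rk$ and $\cl$ for rank and closure in the matroid of $\A$. A flat is \emph{irreducible} if its matroid is connected. In an irreducible flat of rank at least $2$, every element lies in a circuit. For weights $w_H$ and $S\subseteq\A$, we put $w(S)=\sum_{H\in S}w_H$.

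\subsection{A balanced metric}

\begin{lemma}\label{lem:metric}
There are positive rational numbers $w_H$ with $w(\A)=r$, and unit vectors $u_H$ in a Hermitian space $E$, such that:
\begin{enumerate}
\item[(a)] $\sum_{H}w_H|\langle x,u_H\rangle|^2\le2|x|^2$ for all $x\in E$;
\item[(b)] for every $S\subseteq\A$, the vectors $u_H$ with $H\in S$ span a space of dimension at most $\rk S$;
\item[(c)] for every circuit $C$, the vectors $u_H$, with $H$ running over the elements of largest weight in $C$, are linearly dependent.
\end{enumerate}
\end{lemma}

\begin{proof}
Build a chain of flats $\emptyset=\A_0\subsetneq\A_1\subsetneq\dots\subsetneq\A_s=\A$ by choosing $\A_j\supsetneq\A_{j-1}$ to maximize
\[
\rho_j=|\A_j\setminus\A_{j-1}|\,/\,(\rk\A_j-\rk\A_{j-1}).
\]
Then $\rho_j\ge\rho_{j+1}$, since otherwise $\A_{j+1}$ would have been a better choice than $\A_j$.

Let $W_j\subseteq V^*$ be the span of the forms in $\A_j$, and let $E=\bigoplus_j W_j/W_{j-1}$. For $H\in\A_j\setminus\A_{j-1}$, put $w_H=1/\rho_j$, and let $v_H\ne0$ be the image of $\ell_H$ in $W_j/W_{j-1}$. Then $w(\A)=r$. We will take $u_H=v_H/|v_H|$ for a suitable metric.

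The span of the forms in $S$ has an associated graded subspace of the same dimension in $E$, and this subspace contains $v_H$ for $H\in S$. This gives (b). For (c), take the least $j$ with $C\subseteq\A_j$ and reduce the relation among the forms in $C$ modulo $W_{j-1}$. The elements of $C\setminus\A_{j-1}$ have the largest weight in $C$, because the $\rho_j$ do not increase.

It remains to choose the metric; we follow \cite{Ba,Fo}. By maximality of each $\rho_j$, we have $w(S)\le\dim\operatorname{span}\{v_H\mid H\in S\}$ for every $S$. By Edmonds' description of the base polytope \cite{Ed}, $w$ is thus a convex combination of indicator vectors of sets $I$ for which $(v_H)_{H\in I}$ is a basis of $E$. Choose coordinates on $E$. For $\tau\in\mathbb{R}^\A$, put
\[
G(\tau)=\sum_H e^{\tau_H}v_Hv_H^*,\qquad \phi(\tau)=\log\det G(\tau)-\sum_Hw_H\tau_H .
\]
By the Cauchy--Binet formula, $\det G(\tau)\ge c\max_I e^{\tau(I)}$ for some $c>0$. So $\phi$ is bounded below, and hence has points where its gradient is arbitrarily small. We have $\partial\phi/\partial\tau_H=e^{\tau_H}v_H^*G^{-1}v_H-w_H$. Choose $\tau$ such that $e^{\tau_H}v_H^*G^{-1}v_H\ge w_H/2$ for all $H$, and give $E$ the inner product $\langle x,y\rangle=y^*G^{-1}x$. Then $\sum_He^{\tau_H}|\langle x,v_H\rangle|^2=|x|^2$ and $e^{\tau_H}|v_H|^2\ge w_H/2$, which gives (a).
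\end{proof}

Call two distinct hyperplanes $H$ and $H'$ \emph{adjacent} if $|\langle u_H,u_{H'}\rangle|^2\ge1/(2k^2)$. For $H\in\A$ and $J\subseteq\A$, let $\deg_JH$ be the total weight of the elements of $J$ adjacent to $H$.

\begin{lemma}\label{lem:core}
Let $X$ be an irreducible flat with $2\le\rk X\le k$, and put $\theta=w(X)/(4k)$. There is a nonempty set $J\subseteq X$ such that $\deg_JH\ge\theta$ for all $H\in J$.
\end{lemma}

\begin{proof}
Let $\omega$ be the largest weight of an element of $X$.

Suppose first that $\omega\ge\theta$. An element of weight $\omega$ lies in a circuit inside $X$, and this circuit has at most $k+1$ elements. By (c), there is a nontrivial linear relation among at most $k+1$ unit vectors $u_H$, with $H\in X$ of weight $\omega$. Take the inner product of this relation with the vector whose coefficient is largest in absolute value. We find $H\ne H'$ of weight $\omega$ with $|\langle u_H,u_{H'}\rangle|\ge1/k$. Then $J=\{H,H'\}$ will do.

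Now suppose that $\omega<\theta$. By (b), the positive semidefinite operator $B=\sum_{H\in X}w_Hu_Hu_H^*$ has rank at most $k$. Therefore
\[
\sum_{H,H'\in X}w_Hw_{H'}|\langle u_H,u_{H'}\rangle|^2=\tr B^2\ge(\tr B)^2/k=4\theta\,w(X).
\]
The terms with $H=H'$ contribute less than $\theta\,w(X)$. The nonadjacent pairs contribute at most $w(X)^2/(2k^2)\le\theta\,w(X)$. Hence $\sum w_Hw_{H'}>2\theta\,w(X)$, where the sum runs over ordered adjacent pairs in $X$.

Delete from $X$, one at a time, elements whose degree in the remaining set is less than $\theta$. Deleting $H$ lowers the last sum by less than $2\theta w_H$. The process therefore stops at a nonempty set $J$.
\end{proof}

\subsection{Linked bases}

\begin{definition}
A sequence $(H_1,\dots,H_i)$ is \emph{linked} if, for $1\le t<i$, the hyperplane $H_{t+1}$ lies outside $\cl(H_1,\dots,H_t)$ and is adjacent to some element of that flat. For a flat $L$ of rank $i\geq 1$, define $\Phi(L)\ge0$ by
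\[
\Phi(L)^i=\sum w_{H_1}\cdots w_{H_i},
\]
where the sum is over the linked sequences $(H_1,\dots,H_i)$ with closure $L$.
\end{definition}

The next two lemmas say that linked sequences are rare in $\A$, but plentiful inside each irreducible flat.

\begin{lemma}\label{lem:rare}
For every $i\ge1$, we have $\sum_{\rk L=i}\Phi(L)^i\le r\,(4k^2)^{i-1}(i-1)!$.
\end{lemma}

\begin{proof}
Let $S$ be a flat of rank $t$, and let $\pi$ be the orthogonal projection onto the span of the $u_H$ with $H\in S$. By (a) and (b), $\sum_{H\in\A}w_H|\pi u_H|^2\le2t$. A hyperplane adjacent to an element of $S$ has $|\pi u_H|^2\ge1/(2k^2)$, so all such hyperplanes together have weight at most $4k^2t$.

Thus the choices for $H_1$ have total weight $r$, and, given $H_1,\dots,H_t$, the choices for $H_{t+1}$ have total weight at most $4k^2t$.
\end{proof}

\begin{lemma}\label{lem:many}
Every irreducible flat $X$ with $2\le\rk X\le k$ contains a flat $L$ with $\rk L\ge2$ and $\Phi(L)\ge w(X)/(4k^2)$.
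\end{lemma}

\begin{proof}
Put $\delta=w(X)/(4k^2)$. Call a nonempty set $J\subseteq X$ \emph{rich} if $\deg_JH\ge\delta\rk J$ for all $H\in J$. Rich sets exist by Lemma~\ref{lem:core}. Choose one, $J$, of least rank $i$, and let $L=\cl J$. As $J$ contains two distinct hyperplanes, $i\ge2$. Also $w(J)\ge\delta$.

Let $H_1,\dots,H_t\in J$ be independent, with $1\le t<i$, and let $S$ be their closure. We claim that the elements of $J\setminus S$ adjacent to some element of $S$ have total weight at least $\delta$. If not, every $H\in J\cap S$ would satisfy
\[
\deg_{J\cap S}H\ge\delta i-\delta\ge\delta t .
\]
Then $J\cap S$ would be a rich set of rank $t<i$, a contradiction.

So we can build linked sequences of length $i$ in $J$ with choices of total weight at least $\delta$ at every step. Each has closure $L$, and hence $\Phi(L)^i\ge\delta^i$.
\end{proof}

\subsection{An auxiliary polynomial}
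From now on $r\ge(2k)^8$, and $\Lambda$ is as in Theorem~\ref{thm:rank}. A flat $L$ of rank $i\le k$ determines a linear subspace $\Lambda_L\subset\Lambda$ of codimension $i$. If $L\subseteq X$ as sets of hyperplanes, then $\Lambda_X\subseteq\Lambda_L$.

\begin{proposition}\label{prop:poly}
For all large $m$, there is a nonzero form $g$ of degree $m$ on $\Lambda$ which vanishes to order at least $2m\,w(X)/r$ along $\Lambda_X$, for every irreducible flat $X$ with $2\le\rk X\le k$.
\end{proposition}

\begin{proof}
For each flat $L$ with $2\le\rk L\le k$, put $\nu_L=8k^2\Phi(L)/r$. By Lemma~\ref{lem:many}, it is enough to find $g\neq0$ vanishing to order at least $\mu_L=\lceil m\nu_L\rceil$ along each $\Lambda_L$.

Let $i=\rk L$, and choose coordinates with $\Lambda_L=\{x_1=\dots=x_i=0\}$. The condition at $L$ says that $g$ has no monomials of degree less than $\mu_L$ in $x_1,\dots,x_i$. It thus amounts to at most $\binom{\mu_L+i-1}{i}\binom{m+k-i}{k-i}$ linear equations. As $m\to\infty$, the ratio of this number to the dimension $\binom{m+k}{k}$ of the space of forms tends to $\binom ki\nu_L^i$.

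By Lemma~\ref{lem:rare} and the inequality $\binom ki(i-1)!\le k^i/2$ for $i\ge2$,
\[
\sum_{i=2}^k\ \sum_{\rk L=i}\binom ki\nu_L^i
\le\sum_{i=2}^k\frac{k^i}{2}\Big(\frac{8k^2}{r}\Big)^i r\,(4k^2)^{i-1}
=4k^3\sum_{i=2}^k\Big(\frac{32k^5}{r}\Big)^{i-1}.
\]
Since $32k^5/r\le1/(8k^3)\le1/64$, the right side is at most $\frac12\cdot\frac{64}{63}<1$. For large $m$ there are therefore fewer equations than unknowns.
\end{proof}

\subsection{The support of low-degree cohomology}
We need the Lefschetz theorem of Goresky and MacPherson \cite[Part~II, \S1.2]{GM}, in the following case. Let $U'$ be a smooth connected variety of dimension $k$, and let $f\colon U'\to\C^n$ be an algebraic map with finite fibers. Then, for all large $R$, the pair $(U',\{|f|>R\})$ is $(k-1)$-connected. Here $\{|f|>R\}$ is the preimage of a small neighborhood of the hyperplane at infinity. In particular, for any local system on $U'$, restriction to $\{|f|>R\}$ is injective on cohomology in degrees less than $k$.

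\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Choose $m$ large and such that all the numbers $e_H=(m+1)w_H/r$ are integers. Take $g$ as in Proposition~\ref{prop:poly}, and put $Z=\{g=0\}$ and $U'=(U\cap\Lambda)\setminus Z$. With homogeneous coordinates $x_0,\dots,x_k$ on $\Lambda$, define
\[
f=(f_0,\dots,f_k)\colon U'\to\C^{k+1},\qquad f_a=x_a\,g\Big/\prod_{H\in\A}\ell_H^{e_H}.
\]
This makes sense because $\sum e_H=m+1$. The map $f$ is injective, since its projectivization is the inclusion of $U'$ in $\Lambda$.

Let $\widetilde\Lambda\to\Lambda$ be the minimal wonderful model of the induced arrangement \cite{DP}, and let $j\colon U\cap\Lambda\to\widetilde\Lambda$ be the inclusion. The boundary is a divisor with simple normal crossings. Its components are the strict transforms $D_H$ of the hyperplanes, and one divisor $E_X$ for each irreducible flat $X$ with $2\le\rk X\le k$. The valuation along $E_X$ is the order of vanishing along $\Lambda_X$. Hence
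\[
\operatorname{ord}_{E_X}f_a\ \ge\ 2m\,w(X)/r-(m+1)\,w(X)/r\ \ge\ 0 .
\]
So $f$ extends to a regular map on $\widetilde\Lambda\setminus D$, where $D=\bigcup_HD_H$.

At a point of $D_H$, the stalk of $Rj_*\L$ is the cohomology of a free abelian group containing a meridian $\gamma_H$. On this cohomology $\gamma_H-1$ acts both as zero and invertibly, so the stalk vanishes. Therefore
\[
\varinjlim_{\mathcal N}H^p(\mathcal N\cap U\cap\Lambda,\L)=H^p\big(D,(Rj_*\L)|_D\big)=0,
\]
where $\mathcal N$ runs over the open neighborhoods of $D$ in $\widetilde\Lambda$.

Now let $\xi\in H^p(U,\L)$ with $p<k$. We have just seen that $\xi$ restricts to zero on $\mathcal N\cap U\cap\Lambda$ for some $\mathcal N$. The map $f$ is bounded on the compact set $\widetilde\Lambda\setminus\mathcal N$. So, for large $R$, the subset $\{|f|>R\}$ of $U'$ lies in $\mathcal N$, and $\xi$ restricts to zero on it. By the Lefschetz theorem, $\xi$ restricts to zero on $U'$.
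\end{proof}

\begin{remark}\label{rem:spike}
The hypersurface $Z$ cannot be dispensed with. For $n\ge2$, take the hyperplanes $x_i=0$ and $x_i=x_0$ in $\PP^n$, where $1\le i\le n$. Give them monodromies $a\ne1$ and $a^{-1}$, respectively. The resulting local system $\L$ is trivial on $Z_0=U\cap\{x_0=0\}$. On the other hand, $U\setminus Z_0=(\C\setminus\{0,1\})^n$ has twisted cohomology only in degree $n$. By the Gysin sequence, $H^0(Z_0,\L)$ injects into $H^2(U,\L)$. The arrangement has rank $n+1$, which is arbitrary.
\end{remark}

\section{Applications}\label{sect:apps}

\subsection{Holomorphic forms on abelian covers}
Call a regular $p$-form on a smooth variety \emph{logarithmic} if it has logarithmic poles on a normal crossings compactification. By Deligne \cite[\S3.2]{De71}, this notion is independent of the compactification and is preserved by pullback. Moreover, logarithmic forms are closed and inject into cohomology.

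\begin{lemma}\label{lem:log}
Let $p\ge1$, let $\A$ be essential of rank at least $(2p+2)^8$, and let $\pi\colon\widetilde U\to U$ be a finite abelian cover. Let $\chi$ be a character of the deck group with $\chi(\gamma_H)\ne1$ for all $H$. Then there is no nonzero logarithmic $p$-form on $\widetilde U$ with character $\chi$.
\end{lemma}

\begin{proof}
Suppose $\omega$ is such a form. For a general $(p+1)$-plane $\Lambda$, its restriction to $\pi^{-1}(U\cap\Lambda)$ is nonzero. Take $Z$ as in Theorem~\ref{thm:rank}, with $k=p+1$. The restriction of $\omega$ to $\pi^{-1}((U\cap\Lambda)\setminus Z)$ is a nonzero logarithmic form, so its cohomology class is nonzero.

But the $\chi$-eigenspace of $H^p(\widetilde U,\C)$ is $H^p(U,\L)$, for a rank one local system $\L$ with nontrivial monodromy around every hyperplane. This contradicts Theorem~\ref{thm:rank}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
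The deck group acts on the holomorphic $p$-forms on $Y$, so it suffices to treat a nonzero eigenform $\omega$, with character $\chi$. It descends to the quotient by $\ker\chi$. There it is holomorphic on any smooth projective model, being a multiple of the trace of $\omega$. Since $\PP(V)$ has no holomorphic $p$-forms, $\chi$ is nontrivial.

Let $\B=\{H\mid\chi(\gamma_H)\ne1\}$ and $X=\bigcap_{H\in\B}H$. Let $\overline\B$ be the essential arrangement in $V/X$ induced by $\B$. The cyclic cover defined by $\chi$ is unramified over $\PP(M(\B))$, which is a bundle of affine spaces over $\PP(M(\overline\B))$. It is therefore birational to $Y'\times\PP^{\dim X}$, where $Y'$ is a smooth projective model of a cyclic cover of $\PP(M(\overline\B))$. Hence $\omega$ is pulled back from a nonzero holomorphic form on $Y'$.

This form has character $\chi$, which is nontrivial on every meridian of $\overline\B$. By Lemma~\ref{lem:log}, $\codim X=\rk\overline\B<(2p+2)^8$.
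\end{proof}

\begin{remark}
The best possible bound on $\codim X$ is at least $4p$. Consider the twelve hyperplanes $x_i=\pm x_j$ in $\C^4$ and the function
\[
z=\frac{(x_0^2-x_1^2)(x_2^2-x_3^2)}{(x_0^2-x_2^2)(x_1^2-x_3^2)}.
\]
The triple cover $y^3=z(z-1)$ is branched along all twelve, and it carries the holomorphic form $dz/y^2$, pulled back from an elliptic curve. The product of $p$ copies gives a $p$-form whose character is nontrivial on every hyperplane of an arrangement of rank $4p$.
\end{remark}

\subsection{Milnor fibers}
Let $F=\{\prod_H\ell_H=1\}$ be the Milnor fiber of an essential arrangement $\A$. It is a cyclic cover of $U$ of degree $|\A|$. The $\lambda$-eigenspace of the monodromy on $H^p(F,\C)$ is the cohomology of $U$ in a rank one local system whose monodromy around every hyperplane is $\lambda^{\pm1}$. By \cite{Li,CDO}, if $\lambda\neq1$ occurs in degree $p$, then its order divides $|\A_X|$ for some irreducible flat $X$ of codimension at most $p+1$. We obtain a condition involving all the hyperplanes at once. For $K\in\A^X$, put $m_K=\#\{H\in\A\mid H\cap X=K\}$.

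\begin{corollary}
Let $\lambda\ne1$ be an eigenvalue of the monodromy on $H^p(F,\C)$.
\begin{enumerate}
\item There is a flat $X$ of codimension at most $2p$ such that the order of $\lambda$ divides $|\A_X|$ and all the multiplicities $m_K$, for $K\in\A^X$.
\item If $\A$ has rank at least $(2p+2)^8$, then the $\lambda$-eigenspace contains no nonzero class of a logarithmic $p$-form.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $M\cong U\times\C^*$, the eigenspace embeds in $H^p(M,\L_t)$ for the corresponding constant character $t$. Theorem~\ref{thm:flat} gives a flat $X$ with $\lambda^{m_K}=1$ for all $K$. As $\lambda^{|\A|}=1$, also $\lambda^{|\A_X|}=1$. The second claim is Lemma~\ref{lem:log}.
\end{proof}

\subsection{Character sums}
Let $\A$ be an arrangement of $n$ linear hyperplanes in $\FF_q^r$, with defining forms $\ell_H$, and let $\chi_H$ be multiplicative characters of $\FF_q$. Let $\nu$ be the least codimension of a flat $X$ such that $\prod_{H\cap X=K}\chi_H=1$ for all $K\in\A^X$.

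\begin{corollary}
There is a constant $c$, depending only on $n$ and $r$, such that
\[
\Big|\sum_{x\in M(\FF_q)}\ \prod_{H\in\A}\chi_H(\ell_H(x))\Big|\le c\,q^{\,r-\nu/4}.
\]
\end{corollary}

\begin{proof}
We first check that the rank one case of Theorem~\ref{thm:flat} holds over $\overline\FF_q$ for the Kummer sheaf $\L$ attached to the $\chi_H$. If $\prod\chi_H\ne1$, then $\L$ has no cohomology, because $M\cong\mathbb G_m\times U$. Otherwise $Rj_*\L$ is $\mathbb G_m$-equivariant. By the contraction lemma \cite{Sp}, the cohomology of an equivariant complex on a vector space is its stalk at the origin. So $H^*(M,\L)=H^*(H_0,\F)$, with $\F=(Rj_*\L)|_{H_0}$ as before.

Let $X\subseteq H_0$ be a flat of codimension $d$, and let $\mathcal K$ be the derived direct image on $V/X$ of the Kummer sheaf of $\A_X$. On the complement of the hyperplanes not containing $X$, the complex $Rj_*\L$ is the pullback of $\mathcal K$, tensored with the lisse Kummer sheaf of $\A\setminus\A_X$. The latter restricts on $X^\circ$ to the Kummer sheaf $\L^X$ with characters $\prod_{H\cap X=K}\chi_H$. Hence the cohomology of $\F$ with supports in $X^\circ$ is $H^*(X^\circ,\L^X)\otimes H^*(C)$, where $C=i_0^!(\mathcal K|_{H_0/X})$.

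Restriction to a principal divisor has perverse amplitude $[-1,0]$ by \cite[Cor.~4.1.10]{BBD}, so $C$ lies in degrees at least $d-1$. Also $C=0$ if $d=1$ and $\chi_{H_0}\ne1$. The induction of \S\ref{sect:flat} now applies unchanged.

Applying this to $\L^{-1}$ and using Poincar\'e duality, we get $H^i_c(M,\L)=0$ for $i>2r-\nu/2$. The Frobenius eigenvalues on $H^i_c$ have absolute value at most $q^{i/2}$ by \cite[Thm.~3.3.1]{De80}. The sum of the dimensions of these groups is bounded in terms of $n$ and $r$ by \cite[Thm.~12]{Ka}. The trace formula completes the proof.
\end{proof}

The exponent is sharp. For the arrangement of Remark~\ref{rem:sharp}, with a fixed cubic character on every hyperplane, we have $r=\nu=2p$. The sum is the $p$-th power of $q-1$ times a Jacobi sum, so its absolute value is $(q-1)^pq^{p/2}$.

\end{document}
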